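\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\hG}{\hat{G}}
\newcommand{\oBG}{\overline{BG}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bd}{\mathbf{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}
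\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Mod}{Mod}

\title{Bounded characteristic classes in all degrees via quasi-cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bounded cohomology; characteristic class; quasi-morphism; foliated bundle; diffeomorphism group; contactomorphism group.}

\begin{document}

\begin{abstract}
Kawasaki and Maruyama described the bounded characteristic classes of degree two of foliated $G$-bundles by quasi-morphisms on the universal covering of $G$. We extend their isomorphism to an isometry in every degree. For the diffeomorphism and contactomorphism groups of any closed manifold, we prove that every bounded class, of any degree, is a characteristic class. As an application, the comparison maps of $\Homeo_0(M)$ and $\Diff_0(M)$ vanish in all positive degrees when $M$ is a closed orientable surface or a closed orientable irreducible $3$-manifold. We also show that the Gromov norm of a homogeneous quasi-morphism is exactly half of its defect, which gives the best constant in the Milnor--Wood type inequality.
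\end{abstract}

\maketitle

\section{Key theorems}\label{sec:key}

Let $G$ be a topological group, and write $G^\delta$ for the underlying discrete group. Unless stated otherwise, $G$ is path-connected, locally path-connected and semilocally simply connected, and $\pi\colon\tG\to G$ is its universal covering. All coefficients are real, and $H^n(G)$ and $H^n_b(G)$ denote the ordinary and the bounded cohomology of $G^\delta$. Consider the maps
\[
H^n_b(G)\xrightarrow{\ c_G\ }H^n(G)\xleftarrow{\ B\iota^*\ }H^n(BG),
\]
where $c_G$ is the comparison map and $\iota\colon G^\delta\to G$ is the identity. The elements of $\im(c_G)$ are the \emph{bounded} classes, and those of $\im(B\iota^*)$ are the \emph{characteristic classes} of foliated $G$-bundles. For a bounded class $c$, let $\|c\|_\infty$ be the infimum of the sup norms of its cocycles.

Let $Q(\cdot)$ denote the space of homogeneous quasi-morphisms. For $n=2$, Kawasaki and Maruyama \cite[Theorem 1.1]{KM} constructed an isomorphism
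\begin{equation}\label{eq:KM}
\fd\colon Q(\tG)\big/\big(H^1(\tG)+\pi^*Q(G)\big)\xrightarrow{\ \cong\ }\im(c_G)\cap\im(B\iota^*).
\end{equation}

In higher degrees we replace $\tG$ by the homotopy fiber $j\colon\oBG\to BG^\delta$ of $B\iota$, whose fundamental group is $\tG$. In the model that we use, the cochains on $\oBG$ are the left-invariant singular cochains on $G$. A \emph{quasi-cocycle} is a cochain $\varphi$ with $\|\delta\varphi\|_\infty<\infty$. Let $Q^k(\cdot)$ be the space of quasi-cocycles of degree $k$ modulo bounded cochains and coboundaries, and put
\[
\cN^n(G)=Q^{n-1}(\oBG)\big/\big(H^{n-1}(\oBG)+j^*Q^{n-1}(G)\big),
\]
where $H^{n-1}(\oBG)$ stands for its image. We measure an element of $\cN^n(G)$ by the infimum of $\|\delta\varphi\|_\infty$ over its representatives. Let $\cN^n_{\mathrm{tr}}(G)$ be the subspace represented by transgressive quasi-cocycles (Definition \ref{def:tr}).

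\begin{theorem}\label{thm:general}
For every $n\geq2$ there is an isometric isomorphism
\[
\fd\colon\cN^n(G)\xrightarrow{\ \cong\ }\im(c_G)\cap\Ker(j^*)\subset H^n(G),
\]
which maps $\cN^n_{\mathrm{tr}}(G)$ onto $\im(c_G)\cap\im(B\iota^*)$. For $n=2$ we have $\cN^2_{\mathrm{tr}}(G)=\cN^2(G)$, and $\fd$ is the isomorphism \eqref{eq:KM}.
\end{theorem}

Theorem \ref{thm:general} is a formal consequence of Gromov's mapping theorem. The transgression condition cannot be dropped from it, even for Lie groups (Example \ref{ex:Lie}). Our main theorem says that for diffeomorphism and contactomorphism groups the condition is automatic, and that the isomorphism accounts for \emph{all} bounded classes.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected smooth manifold of positive dimension. Let $\hG$ be either $\Diff^r(M)$ with $1\leq r\leq\infty$, or the group $\Cont(M,\xi)$ of smooth diffeomorphisms preserving a cooriented contact structure $\xi$. Let $G$ be an open, not necessarily connected, subgroup of $\hG$, and let $n\geq1$.
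\begin{enumerate}
\item We have $\im(c_G)\subset\im(B\iota^*)$ in $H^n(G)$. In particular, if $G$ is connected and $n\geq2$, then $\fd$ is an isometric isomorphism
\[
\frac{Q^{n-1}(\oBG)}{H^{n-1}(\oBG)+j^*Q^{n-1}(G)}\xrightarrow{\ \cong\ }\im(c_G)\cap\im(B\iota^*)=\im(c_G).
\]
\item Suppose that $\hG=\Diff^r(M)$, and that $M$ is an orientable surface or $\dim M\geq3$. Then every bounded class in $H^n(G)$ equals $B\iota^*u$ for some $u\in H^n(BG)$ whose pullback to $BK$ is zero for every smooth action of a compact connected Lie group $K$ on $M$.
\end{enumerate}
\end{theorem}

In degree two, the norm can also be computed from homogeneous quasi-morphisms. Let $D(\mu)=\|\delta\mu\|_\infty$ denote the defect of $\mu$.

\begin{theorem}\label{thm:norm}
\leavevmode
\begin{enumerate}
\item For every group $\Gamma$ and every $\mu\in Q(\Gamma)$, the class $[\delta\mu]\in H^2_b(\Gamma)$ has norm $D(\mu)/2$.
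\item Let $c\in H^2(G)$ be a bounded characteristic class. Then the minimum $D_c=\min\{D(\mu)\mid\mu\in Q(\tG),\ \fd(\mu)=c\}$ exists and equals $2\|c\|_\infty$. Moreover, $D_c$ is the least constant for which
\[
|\langle c(E),[\Sigma_h]\rangle|\leq D_c\,(2h-2)
\]
holds for all foliated $G$-bundles $E$ over closed oriented surfaces $\Sigma_h$ of genus $h\geq1$.
\end{enumerate}
\end{theorem}

The lower bound in (1) is due to Bavard \cite{Bav}. Rolli \cite[Section 1.1]{Rol} proved the equality for split quasi-morphisms and recorded the general case as an open question. Part (2) halves the constant in the Milnor--Wood type inequality of \cite{KM}.

\begin{remark}
The Euler class of $\Diff^r_+(S^1)$ shows that Theorem \ref{thm:main} (2) fails in dimension one. Our proof of (2) does not cover non-orientable surfaces. For Hamiltonian diffeomorphism groups we obtain Theorems \ref{thm:general} and \ref{thm:norm}, but no version of Theorem \ref{thm:main}.
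\end{remark}

\section{Applications to transformation groups}\label{sec:app}

\subsection{Unboundedness of characteristic classes}

Characteristic classes of real algebraic groups are bounded \cite{Gro}, and the connected Lie groups with this property were determined in \cite{CCMP}. For transformation groups of closed manifolds, the closest earlier results known to us concern particular manifolds.
\begin{itemize}
\item For the circle, the Godbillon--Vey class is unbounded \cite{Thu72}, and the bounded cohomology is the polynomial ring on the Euler class \cite{MN}. The latter result contains Theorem \ref{thm:main} (1) for $\Diff^r_+(S^1)$.
\item The Euler classes of degree two of $\Homeo_0(M)$ are unbounded for the torus \cite{MR} and for certain Seifert fibered $3$-manifolds \cite{Mann}.
\item The group $H^4_b(\Homeo_0(S^3))$ is zero, and so are $H^2_b$ and $H^3_b$ of $\Homeo_0(S^m)$ for $m\geq2$. There are smooth versions of these statements \cite{MN}.
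\item Many polynomials in the Pontryagin classes of topological sphere bundles are unbounded, including all powers of $p_1$ for $S^2$ and $S^3$ \cite{FMN}.
\item The groups $\Diff^r_+(S^m)$ are boundedly acyclic for $m\geq4$ \cite{Zho}. On the other hand, the Euler class of foliated sphere bundles is weakly bounded \cite{Mar}.
\end{itemize}

Theorem \ref{thm:main} (1) extends Thurston's example to all closed manifolds and all degrees: a class of $\Diff^r(M)$ or $\Cont(M,\xi)$ of positive degree is unbounded whenever it is non-zero on a foliated bundle whose underlying bundle is trivial. For characteristic classes we obtain the following.

\begin{corollary}\label{cor:compact}
Let $M$ be a closed connected smooth manifold which is an orientable surface or has dimension at least $3$. Let a compact connected Lie group $K$ act smoothly on $M$. If $n\geq1$ and $u\in H^n(B\Homeo_0(M))$ is non-zero on $BK$, then $B\iota^*u$ is unbounded.
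\end{corollary}

\begin{corollary}\label{cor:lowdim}
Let $M$ be a closed connected orientable surface or a closed connected orientable irreducible $3$-manifold. Let $G$ be $\Homeo_0(M)$ or $\Diff^r_0(M)$ with $1\leq r\leq\infty$. Then $c_G=0$ in every positive degree.
\end{corollary}

\begin{example}
We have $H^*(\Homeo_0(T^2))=\RR[e_1,e_2]$ and $H^*(\Homeo_0(S^3))=\RR[e,p_1]$. In both rings, every non-zero class of positive degree is unbounded.
\end{example}

\subsection{Bounded cohomology of diffeomorphism and contactomorphism groups}

When $H^1(\tG)=0$, Kawasaki and Maruyama embed $Q(\tG)$ into $H^2_b(G)$. For the groups considered here their map is onto.

\begin{corollary}\label{cor:H2}
Let $M$ be closed and connected, and let $G$ be $\Diff^r_0(M)$ with $1\leq r\leq\infty$, or $\Cont_0(M,\xi)$. Then $H^2_b(G)$ is isometrically isomorphic to $Q(\tG)/H^1(\tG)$ with the norm $D/2$.
\end{corollary}

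The proof of Theorem \ref{thm:main} also detects bounded classes that vanish in ordinary cohomology. Let $\Mod_h$ denote the mapping class group of $\Sigma_h$.

\begin{corollary}\label{cor:MMM}
Let $h\geq2$. If $\beta\in H^n_b(\Mod_h)$ is non-zero in $H^n(\Mod_h)$, then its pullback to $H^n_b(\Diff^\infty_+(\Sigma_h))$ is non-zero.
\end{corollary}

The Miller--Morita--Mumford class $\kappa_i$ vanishes in $H^{2i}(\Diff^\infty_+(\Sigma_h))$ for $i>2$ \cite{Mor87}, and Bowden asked whether it also vanishes in bounded cohomology \cite[Section 3.2]{NY}. For odd $i$ and large $h$, the class $\kappa_i\in H^{2i}(\Mod_h)$ is non-zero \cite{Mor87} and bounded \cite{Mor88}. Corollary \ref{cor:MMM} therefore gives a negative answer, for every choice of a bounded representative on $\Mod_h$.

\subsection{Organization of the paper}

Section \ref{sec:prel} states the results on bounded cohomology that we use. Theorem \ref{thm:general} is proved in Section \ref{sec:general}. Section \ref{sec:diff} contains the proofs of Theorem \ref{thm:main} and of Corollaries \ref{cor:compact}, \ref{cor:lowdim} and \ref{cor:MMM}. Theorem \ref{thm:norm} and Corollary \ref{cor:H2} are proved in Section \ref{sec:MW}.

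\section{Preliminaries}\label{sec:prel}

\subsection{Bounded cohomology and quasi-cocycles}

For a simplicial set $Z$, the space $Q^k(Z)$ is the cohomology of $C^*(Z)/C^*_b(Z)$. For groups this theory was studied in \cite{KKMMM}, and homogenization identifies $Q^1(\Gamma)$ with $Q(\Gamma)$. There is a natural long exact sequence
\begin{equation}\label{eq:les}
H^{n-1}_b(Z)\to H^{n-1}(Z)\to Q^{n-1}(Z)\xrightarrow{\ \bd\ }H^n_b(Z)\to H^n(Z),
\end{equation}
where $\bd[\varphi]=[\delta\varphi]$.

\begin{theorem}[Mapping theorem \cite{Gro,Iva}]\label{thm:mapping}
A map of connected Kan complexes which is surjective on fundamental groups, with amenable kernel, induces an isometric isomorphism on $H^*_b$.
\end{theorem}

The references treat spaces. The form above follows because a Kan complex is simplicially homotopy equivalent to the singular complex of its realization.

A homogeneous quasi-morphism $\mu$ is invariant under conjugation and satisfies
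\begin{equation}\label{eq:Bavard}
|\mu([a,b])|\leq D(\mu),\qquad\|\bd\mu\|_\infty\geq D(\mu)/2
\end{equation}
(see \cite{Bav} or \cite[Chapter 2]{Cal}).

\subsection{Bounded acyclicity}

A group is \emph{boundedly acyclic} if its bounded cohomology vanishes in positive degrees. Abelian groups have this property. We also use Monod's criterion \cite{Mon}, in the form stated in \cite[Section 2]{MN}.

\begin{theorem}\label{thm:Monod}
Let $\Gamma$ act faithfully on a set, let $Z_0$ be a subset, and let $g\in\Gamma$. Suppose that $g^p(Z_0)\cap Z_0=\emptyset$ for all $p\geq1$, and that every finite subset of $\Gamma$ has a conjugate supported in $Z_0$. Then $\Gamma$ is boundedly acyclic.
\end{theorem}

For a groupoid $\cH$, let $C^{\ell^1}_*(\cH)$ be the complex of absolutely summable chains on its nerve. We call $\cH$ \emph{boundedly acyclic} if it is connected and its vertex groups are boundedly acyclic. In that case the augmented complex $C^{\ell^1}_*(\cH)\to\RR$ is exact. For groups this is due to Matsumoto and Morita \cite[Section 2]{MM}, and an equivalence of groupoids induces a bounded chain homotopy equivalence.

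Let $L$ be an ordered simplicial complex and $\cE$ a groupoid whose objects are the vertices of $L$. A \emph{carrier} assigns to each simplex $s$ a boundedly acyclic subgroupoid $\cH_s\subset\cE$ on the vertices of $s$, so that $\cH_t\subset\cH_s$ for $t\subset s$. A chain map $\phi\colon C_*(L)\to C^{\ell^1}_*(\cE)$ is \emph{carried} by it if $\phi$ fixes the vertices and $\phi(s)\in C^{\ell^1}_*(\cH_s)$ for all $s$. By exactness, the usual acyclic carrier argument gives the following.

\begin{lemma}\label{lem:carrier}
A carried chain map on a subcomplex of $L$ extends to a carried chain map on $L$. Two chain maps with the same carrier are chain homotopic.
\end{lemma}

\section{Construction of cohomology classes from quasi-cocycles}\label{sec:general}

Let $S$ be the singular simplicial group of $G$, and $WS\to\overline WS$ its universal principal bundle. The constant simplices form a subgroup $G^\delta\subset S$. Dividing by it gives a Kan fibration
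\[
\oBG=G^\delta\backslash S\xrightarrow{\ j\ }G^\delta\backslash WS\xrightarrow{\ p\ }\overline WS.
\]
The total space is a Kan complex of type $K(G^\delta,1)$, which we take as our model of $BG^\delta$, and $p$ represents $B\iota$. The fiber is connected, and $j$ induces $\pi\colon\tG\to G$ on fundamental groups. Since $\pi_1(G)$ is abelian, $j^*\colon H^*_b(G)\to H^*_b(\oBG)$ is an isometric isomorphism. We set
\[
\fd=c_G\circ(j^*)^{-1}\circ\bd\colon Q^{n-1}(\oBG)\to H^n(G).
\]

\begin{definition}\label{def:tr}
A quasi-cocycle on $\oBG$ is \emph{transgressive} if it extends to a cochain $\Phi$ on $BG^\delta$ with $\delta\Phi=b-p^*u$, where $b$ is a bounded cochain and $u$ is a cocycle on $\overline WS$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By \eqref{eq:les}, a class $\beta\in H^n_b(G)$ satisfies $j^*\beta\in\im(\bd)$ if and only if $j^*c_G(\beta)=0$. Hence $\im(\fd)=\im(c_G)\cap\Ker(j^*)$. Next, $\fd(x)=0$ holds if and only if $\bd x=j^*\bd y$ for some $y\in Q^{n-1}(G)$. This means that $x-j^*y$ comes from $H^{n-1}(\oBG)$. Thus $\fd$ induces the stated isomorphism.

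We have $\|\fd[\varphi]\|_\infty\leq\|\delta\varphi\|_\infty$ because $j^*$ is isometric. Conversely, let $b$ be a bounded cocycle representing $c\in\im(\fd)$. Then $j^*b=\delta\varphi$ for some cochain $\varphi$, and we have $\fd[\varphi]=c$ and $\|\delta\varphi\|_\infty\leq\|b\|_\infty$. So the isomorphism is isometric.

Suppose that $\delta\Phi=b-p^*u$ as in Definition \ref{def:tr}. The cocycle $j^*p^*u$ is pulled back from a point, so it is the coboundary of a constant cochain. Therefore $j^*\Phi$ is a quasi-cocycle and $\fd[j^*\Phi]=c_G[b]=B\iota^*[u]$. For a given $u$, such a pair $(\Phi,b)$ exists exactly when $B\iota^*[u]$ is bounded. This determines $\fd(\cN^n_{\mathrm{tr}}(G))$.

Finally let $n=2$. Since $BG$ is simply connected, the Serre spectral sequence gives $\Ker(j^*)=\im(B\iota^*)$, and so $\cN^2_{\mathrm{tr}}(G)=\cN^2(G)$. The canonical map $\oBG\to B\tG^\delta$ induces isomorphisms on $H^1$ and $H^*_b$, and an injection on $H^2$. The five lemma applied to \eqref{eq:les} gives $Q(\tG)\cong Q^1(\oBG)$. Under this identification $\fd=c_G\circ(\pi^*)^{-1}\circ\bd$, which is the map of \cite{KM}.
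\end{proof}

\begin{example}\label{ex:Lie}
Let $G=PSL(2,\RR)\times PSL(2,\mathbb C)$, and let $c\in H^5(G)$ be the product of the Euler class $e$ and the hyperbolic volume class. It is bounded, and it is non-zero on a product of torsion-free cocompact lattices. We have $j^*c=0$ because $j^*e=0$, while $H^5(BG)=0$. Hence $\cN^5_{\mathrm{tr}}(G)\neq\cN^5(G)$.
\end{example}

\section{On diffeomorphism and contactomorphism groups}\label{sec:diff}

Let $M$, $\hG$ and $G$ be as in Theorem \ref{thm:main}. We speak of the \emph{smooth case} when $\hG=\Diff^r(M)$, and otherwise of the \emph{contact case}, in which $r=\infty$. Under the hypotheses of Theorem \ref{thm:main} (2), let $V_n\subset H_n(BG)$ be the span of the images of $H_n(BS^1)$ over all smooth circle actions on $M$. In the other cases put $V_n=0$. We prove the following homological statement.

\begin{theorem}\label{thm:homological}
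Let $n\geq1$ and $z\in H_n(G^\delta)$. If $B\iota_*z\in V_n$, then every bounded class vanishes on $z$.
\end{theorem}

The idea is to equip an arbitrary $G$-bundle with a substitute for a flat structure, whose holonomy over each simplex lies in a boundedly acyclic group. This is enough to evaluate bounded cocycles. The slices used for this purpose adapt Thurston's fragmentation of foliated products (\cite{Thu74}; see \cite{Nar}) to bundles without a foliation. The use of carriers is in the spirit of Gromov's vanishing theorem for amenable covers \cite{Gro}. Cutting a circle action into commuting pieces appears in degree two in \cite{MR,Mann}.

\subsection{Standard open sets}

In the smooth case, an open subset of $M$ is \emph{standard} if it is a finite disjoint union of copies of vector bundles, each over a point or a circle and each with a nowhere vanishing section. In the contact case, it is \emph{standard} if it is a finite disjoint union of round balls, each centered at the origin of a Darboux chart containing its closure. We use the Darboux form $dz+x\,dy-y\,dx$. The empty set is standard.

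Every finite set has arbitrarily small standard neighborhoods consisting of balls. Under the hypotheses of Theorem \ref{thm:main} (2), every finite union of orbits of a circle action also has arbitrarily small standard neighborhoods. Indeed, the normal bundle of a circle is then trivial or of rank at least two.

Let $R=x\partial_x+y\partial_y+2z\partial_z$, which is a contact vector field. A bounded open neighborhood of the origin is \emph{star-shaped} if its boundary is smooth and meets each non-constant orbit of $R$ once, transversally. A $C^1$-small perturbation of a round ball is star-shaped.

\begin{lemma}\label{lem:acyclic}
Let $U$ be a standard set in the smooth case, and a finite disjoint union of star-shaped domains in the contact case. Let $\Gamma$ be a subgroup of $\Diff^r_c(U)$, respectively of $\Cont_c(U)$, which contains the identity component. Then $\Gamma$ is boundedly acyclic.
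\end{lemma}

\begin{proof}
We work in all components at once. In the smooth case, let $R$ be the fiberwise radial vector field and $T$ the fiberwise constant field given by a unit section. In the contact case, let $R$ be as above and $T=\partial_z$. These fields can be cut off to have compact support in $U$; in the contact case we cut off their Hamiltonians.

Let $W\subset U$ be a small closed disc bundle around the zero section, respectively a small closed ball around the origin. Take $g\in\Gamma$ which agrees on $W$ with the time-one map of $-R$, and put $Z_0=\operatorname{int}(W)\setminus g(W)$. For $p\geq1$, the set $g^p(Z_0)$ lies in $g(W)$ and so misses $Z_0$. Any compact subset of $U$ can be moved into $Z_0$, by first following $-R$ for a long time and then following $T$. Hence Theorem \ref{thm:Monod} applies.
\end{proof}

\subsection{Bundles and small sets}\label{subsec:bundles}

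Let $X$ be a compact smooth manifold of dimension $d\geq1$ with $\partial X=Y\sqcup Y'$. Let $q\colon E\to X$ be an $M$-bundle with structure group $G$. We assume that $E$ is foliated over $Y$. Over each component of $Y'$, we assume that $E$ is associated with a principal circle bundle and a smooth circle action on $M$. We allow $Y'\neq\emptyset$ only under the hypotheses of Theorem \ref{thm:main} (2).

After attaching collars, $E$ is pulled back from the boundary near $\partial X$. Fix a closed collar $C=Y'\times[0,1]$ of $Y'=Y'\times\{0\}$ inside this region, and put $C'=Y'\times[0,1/2]$. Since the circle is abelian, it acts on $q^{-1}(C)$ preserving each fiber.

We may assume that the transition functions are jointly $C^r$ in the base and fiber variables. To arrange this, embed the fibers in a Euclidean space, continuously in $x\in X$ for the $C^r$-topology, and jointly $C^r$ over the collars. Locally on $X$, the fibers are graphs of sections $s_x$ of the normal bundle of one smooth submanifold. Replace $s_x$ by
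\[
(1-\chi(x))s_x+\chi(x)\sum_i\psi_i(x)s_{x_i},
\]
where $\chi$ is a cut-off function, $\{\psi_i\}$ is a fine partition of unity, and $x_i\in\supp\psi_i$. This small homotopy makes the family jointly $C^r$ on the interior of $\{\chi=1\}$, and keeps it so wherever it already was. Finitely many such steps, supported away from $Y\cup C$, suffice. In the contact case we then smooth the fiberwise contact forms in the same way and apply Gray's stability theorem with parameters. The reduction to $G$ persists because $\hG/G$ is discrete.

Fix a finite atlas of such trivializations. We write them as maps $\theta\colon q^{-1}(O_\theta)\to M$ and call them \emph{charts}. We may assume that each chart extends over a neighborhood of $\overline{O_\theta}$. We include \emph{flat charts} covering $Y$, whose transition functions are locally constant, and \emph{circle charts} covering $C$, which come from local sections of the circle bundles.

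Fix metrics on $E$ and $X$ for which $q$ is $1$-Lipschitz. A \emph{spot of type $0$} is a point of $E$. A \emph{spot of type $1$} is an orbit of the circle in $q^{-1}(C)$. A subset of $E$ is \emph{$(k,\ep)$-small of type $i$} if it lies in the $\ep$-neighborhood of a union of at most $k$ spots of type $i$.

\begin{lemma}\label{lem:engulf}
For $k\geq1$ and $\ep>0$, there exist $\ep'=\ep'(k,\ep)\in(0,\ep)$ and a finite family of standard sets with the following property. Let $i\in\{0,1\}$, and let $\sigma\subset X$ have diameter less than $\ep'$, with $\sigma\subset C$ if $i=1$. Let $Z\subset q^{-1}(\sigma)$ be $(k,\ep')$-small of type $i$. Then there are a chart $\theta$ defined over $\sigma$ and a member $U$ of the family such that
\[
\Omega=q^{-1}(\sigma)\cap\theta^{-1}(U)
\]
contains $Z$ and is $(k,\ep)$-small of type $i$. If $i=0$, then $U$ consists of balls.
\end{lemma}

\begin{proof}
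Consider the compact space $X\times E^k$ if $i=0$, and $C\times q^{-1}(C)^k$ if $i=1$. Let $P$ be its closed subset of tuples $(x;e_1,\dots,e_k)$ with $q(e_l)=x$ for all $l$. For a point of $P$, choose a chart $\theta$ around $x$, which is a circle chart if $i=1$. Choose a standard neighborhood $U$ of the images under $\theta$ of the spots through the $e_l$, using balls if $i=0$. Take it so small that $q^{-1}(x)\cap\theta^{-1}(\overline U)$ lies within $\ep/2$ of these spots. Then there is $\rho>0$ such that, for all nearby tuples $(x';e'_1,\dots,e'_k)$:
\begin{itemize}
\item the ball $B(x',\rho)$ lies in $O_\theta$;
\item the $\rho$-neighborhoods of the spots through the $e'_l$ lie in $\theta^{-1}(U)$;
\item the set $q^{-1}(B(x',\rho))\cap\theta^{-1}(U)$ is $(k,\ep)$-small of type $i$.
\end{itemize}
By compactness, a single $\rho$ and finitely many pairs $(\theta,U)$ serve for all tuples in a neighborhood of $P$. For sufficiently small $\ep'<\rho$, this neighborhood contains every tuple with $\operatorname{dist}(q(e'_l),x')<2\ep'$ for all $l$.

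Given $Z\neq\emptyset$, discard the spots whose $\ep'$-neighborhoods miss $Z$, and repeat one of the others so as to have $k$ spots. Choose points $e'_l$ on them and a point $x'\in\sigma$. The resulting tuple lies in the neighborhood above, and its pair $(\theta,U)$ is as required. If $Z=\emptyset$, take $U=\emptyset$.
\end{proof}

We now fix constants. Put $k_0=0$ and $k_l=(l+1)k_{l-1}+d$ for $1\leq l\leq d$. Choose $\ep_d>0$ such that the $2\ep_d$-neighborhood of $C'$ lies in $C$. Put $\ep_{l-1}=\ep'(k_l,\ep_l)$ for $l=d,\dots,1$, and let $\mathcal U$ be the union of the corresponding finite families of standard sets.

Next choose a $C^r$ partition of unity $\lambda_1,\dots,\lambda_N$ on $E$ in which each function is of one of two kinds:
\begin{enumerate}
\item[(a)] it vanishes over $Y'$, and its support is $(1,\ep_0)$-small of type $0$;
\item[(b)] it is circle-invariant, and its support lies over $C'$ and is $(1,\ep_0)$-small of type $1$.
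\end{enumerate}
To obtain it, take a cut-off function $\chi$ on $X$ supported in $C'$ and equal to $1$ on $Y'$. Multiply a fine invariant partition of unity on $q^{-1}(C)$ by $\chi\circ q$, and a fine partition of unity on $E$ by $1-\chi\circ q$.

Finally choose a smooth triangulation of $X$ and subdivide it barycentrically many times. We require that every simplex has diameter less than $\ep_0$ and lies in the domain of a chart. For simplices in $Y$ we require a flat chart, and for simplices in $Y'$ a circle chart. The further smallness conditions imposed on the mesh below depend only on the data chosen before the subdivision.

\subsection{Slices}

Let $\sigma$ be a simplex, with its affine structure. For $v=(x_1,\dots,x_N)\in\sigma^N$, define the \emph{slice}
\begin{equation}\label{eq:slice}
E_v=\Big\{e\in q^{-1}(\sigma)\ \Big|\ q(e)=\sum_{i=1}^N\lambda_i(e)\,x_i\Big\}.
\end{equation}
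This set does not change when $\sigma$ is replaced by a larger simplex. For $v=(x,\dots,x)$ it is the fiber over $x$.

Identify $q^{-1}(\sigma)$ with $\sigma\times M$ by a chart $\theta$. For $m\in M$, the self-map
\[
x\longmapsto\sum_i\lambda_i(x,m)x_i=x_1+\sum_i\lambda_i(x,m)(x_i-x_1)
\]
of $\sigma$ has Lipschitz constant $O(\operatorname{diam}\sigma)$. For small mesh it is a contraction, and so has a unique fixed point $\gamma_v(m)$. Thus $E_v$ is the graph of $\gamma_v$. By the implicit function theorem, $\gamma_v(m)$ is $C^r$ in $(v,m)$. Its derivatives in $m$ of any fixed positive order at most $r$ tend to zero uniformly with the mesh. In particular, $\theta|_{E_v}\colon E_v\to M$ is a $C^r$-diffeomorphism for \emph{every} chart $\theta$ defined over $\sigma$.

In the contact case, write $\xi=\Ker\alpha$ and put $\eta=\sum_\theta(\psi_\theta\circ q)\,\theta^*\alpha$. Here $\{\psi_\theta\}$ is a partition of unity on $X$, fixed together with the atlas, which uses only flat charts over $Y$. On each fiber, $\eta$ defines the given contact structure. Let $\eta_v$ be the form on $M$ which corresponds to $\eta|_{E_v}$ under $\theta$. By the estimate on $\gamma_v$, the hyperplane field $\Ker\eta_v$ tends to $\xi$ in the $C^\infty$-topology, uniformly as the mesh tends to zero. So for small mesh $\eta$ makes every slice a contact manifold. If $\sigma\subset Y$ and $\theta$ is flat, then $\eta$ is a positive multiple of $\theta^*\alpha$ over $\sigma$, and $\theta|_{E_v}$ is a contactomorphism.

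In both cases the slices form a bundle over $\sigma^N$ with structure group $\hG$; the contact case uses Gray's theorem. Over the diagonal, this bundle is $E|_\sigma$. Since $\sigma^N$ is convex and $\hG/G$ is discrete, the reduction of the structure group to $G$ extends uniquely from the diagonal. Hence each slice has a distinguished $G$-orbit of parametrizations $M\to E_v$, independent of $\sigma$. We call a map $E_v\to E_w$ \emph{admissible} if it is an element of $G$ in these parametrizations. The map
\[
f^\theta_{wv}=(\theta|_{E_w})^{-1}\circ\theta|_{E_v}\qquad(v,w\in\sigma^N)
\]
is always admissible in the smooth case. In the contact case it is admissible when $\sigma\subset Y$ and $\theta$ is flat.

\subsection{The carrier}\label{subsec:carrier}

Order the vertices of the triangulation, and let $L$ be its $N$-th edgewise subdivision \cite{EG}. A vertex of $L$ is a sequence $v=(x_1\leq\dots\leq x_N)$ of vertices of one simplex, and it is placed at the point $\frac1N\sum_ix_i$. Distinct vertices $v^0,\dots,v^l$ span an ordered simplex $s$ of $L$ when all their entries lie in one simplex and
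\[
x^0_1\leq\dots\leq x^l_1\leq x^0_2\leq\dots\leq x^l_2\leq\dots\leq x^0_N\leq\dots\leq x^l_N.
\]
The complex $L$ triangulates $X$. Let $\sigma(s)$ be the simplex spanned by all these entries. The chain above contains at most $d$ strict inequalities. Therefore the set $J(s)=\{i\mid x^0_i\neq x^l_i\}$ has at most $d$ elements, however large $N$ is. Put
\[
A_s=q^{-1}(\sigma(s))\cap\bigcup_{i\in J(s)}\supp\lambda_i.
\]
By \eqref{eq:slice}, the slices at the vertices of $s$, and at all their convex combinations, coincide outside the compact set $A_s$.

Let $\cE$ be the groupoid whose objects are the vertices of $L$ and whose morphisms $v\to w$ are the admissible maps $E_v\to E_w$. A choice of one distinguished parametrization of each slice gives a functor $\cE\to G^\delta$.

\begin{proposition}\label{prop:carrier}
There is a carrier $\{\cH_s\}$ in $\cE$ with the following property. For vertices $v,w$ of $s$ and a chart $\theta$ defined over $\sigma(s)$, the map $f^\theta_{wv}$ belongs to $\cH_s$ whenever it is admissible.
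\end{proposition}

\begin{proof}
Say that $s$ has type $1$ if $\sigma(s)$ meets $C'$, and type $0$ otherwise. By induction on $l=\dim s$, we construct sets
\[
\Omega_s=q^{-1}(\sigma(s))\cap\theta_s^{-1}(U_s),\qquad U_s\in\mathcal U,
\]
such that $\Omega_s$ is $(k_l,\ep_l)$-small of the type of $s$, contains $A_s$, and contains $\Omega_t$ for every face $t$ of $s$. For a vertex take $U_s=\emptyset$.

For $l\geq1$, let $Z$ be the union of $A_s$ and the sets $\Omega_t$ of the $l+1$ facets. We claim that $Z$ is $(k_l,\ep_{l-1})$-small of the type of $s$. If $s$ has type $0$, then so do its facets, and the functions of kind (b) contribute nothing to $A_s$. If $s$ has type $1$, then $\sigma(s)\subset C$, and every point within $\ep_{l-1}$ of $Z$ lies over $C$. So each relevant spot of type $0$ may be replaced by its orbit. In both cases at most $(l+1)k_{l-1}+d=k_l$ spots are needed, which proves the claim. Lemma \ref{lem:engulf} now provides $\Omega_s$.

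For vertices $v,w$ of $s$, let the morphisms $v\to w$ of $\cH_s$ be the admissible maps $f\colon E_v\to E_w$ such that $f(e)=e$ outside some compact subset of $E_v\cap\Omega_s$. Since $E_v\setminus\Omega_s=E_w\setminus\Omega_s$, such a map sends $E_v\cap\Omega_s$ onto $E_w\cap\Omega_s$. Hence $\cH_s$ is a groupoid, and $\cH_t\subset\cH_s$ for $t\subset s$. For any chart $\theta$ over $\sigma(s)$, the map $f^\theta_{wv}$ fixes $E_v\setminus A_s$ pointwise. This proves the stated property. It remains to show that $\cH_s$ is boundedly acyclic.

In the smooth case, the maps $f^\theta_{wv}$ show that $\cH_s$ is connected. The chart $\theta_s$ identifies its vertex groups with $G\cap\Diff^r_c(U_s)$, and Lemma \ref{lem:acyclic} applies.

In the contact case, work in the chart $\theta_s$ and put $v_t=(1-t)v+tw$. The contact forms $\eta_{v_t}$ are independent of $t$ outside the compact subset $\theta_s(A_s)$ of $U_s$. Their Gray isotopy is supported in that subset, and its time-one map defines a morphism $v\to w$ of $\cH_s$. So $\cH_s$ is connected. Its vertex group at $v$ is a subgroup of $\Cont_c(U_s,\Ker\eta_v)$ containing the identity component. Gray's theorem also gives a diffeomorphism of $M$ carrying $\Ker\eta_v$ to $\xi$, which is arbitrarily $C^1$-close to the identity for small mesh. The finite family $\mathcal U$ was fixed before the triangulation. Thus, for small mesh, this diffeomorphism carries $U_s$ to a disjoint union of star-shaped domains, and Lemma \ref{lem:acyclic} applies again.
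\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:homological}]
The subspace $(B\iota_*)^{-1}(V_n)$ is spanned by rational classes, so we may assume that $z$ is rational. Framed bordism is stable homotopy, and hence agrees rationally with homology \cite{Ser}. After multiplying $z$ by a positive integer, we therefore find a bundle $E\to X$ as in Subsection \ref{subsec:bundles} with the following properties. The manifold $X$ is oriented of dimension $n+1$, we have $\partial[X]=[Y]-[Y']$, and the foliated bundle over $Y$ represents $z$. We construct a chain map $\phi\colon C_*(L)\to C^{\ell^1}_*(\cE)$ carried by $\{\cH_s\}$.

For a simplex $s=(v^0,\dots,v^l)$ in $Y$, take a flat chart $\theta$ over $\sigma(s)$. Let $\phi(s)$ be the simplex of the nerve formed by $f^\theta_{v^1v^0},\dots,f^\theta_{v^lv^{l-1}}$. These maps do not depend on the flat chart, so $\phi$ is a carried chain map over $Y$. Flat charts identify $E_v$ canonically with the fiber over $\frac1N\sum_ix_i$, and $f^\theta_{wv}$ then becomes parallel transport. Hence the image of $\phi[Y]$ in the chain complex of $G^\delta$ is a finite cycle representing $z$.

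Now consider a component of $Y'$, with its circle action on $M$. Call a diffeomorphism of $M$ a \emph{twist} if it has the form $m\mapsto a(m)\cdot m$ for an invariant $C^r$ function $a\colon M\to S^1$. Composition of twists corresponds to multiplication of these functions, so the twists form an abelian group. Over $Y'$ every $\lambda_i$ is invariant. Therefore the function $\gamma_v$, computed in a circle chart $\theta$, is invariant. If $\theta'$ is another circle chart, with $S^1$-valued transition function $\tau$, then
\[
\theta'\circ(\theta|_{E_v})^{-1}(m)=\tau(\gamma_v(m))\cdot m,
\]
which is a twist.

It follows that the admissible maps which are twists in circle charts form a well-defined subgroupoid $\cA\subset\cE$ on the vertices of this component. Its vertex groups are abelian. Each $\cA\cap\cH_s$ is connected, since it contains the maps $f^\theta_{wv}$ for a circle chart $\theta$. Thus $\{\cA\cap\cH_s\}$ is a carrier, and we define $\phi$ over this component to be a chain map carried by it. The groupoid $\cA$ is itself boundedly acyclic and $n\geq1$. Summing over the components, we see that $\phi[Y']$ is the boundary of an $\ell^1$-chain.

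By Lemma \ref{lem:carrier}, $\phi$ extends over $L$. Then $\phi[Y]=\partial\phi[X]+\phi[Y']$ is the boundary of an $\ell^1$-chain. Applying the functor $\cE\to G^\delta$, we conclude that every bounded cocycle vanishes on $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard a bounded class $c$ as a linear form on $H_n(G^\delta)$. By Theorem \ref{thm:homological}, it descends to $\im(B\iota_*)$ and vanishes on $\im(B\iota_*)\cap V_n$. Extend it to a linear form $u$ on $H_n(BG)$ vanishing on $V_n$. Then $c=B\iota^*u$. Since $\im(B\iota^*)\subset\Ker(j^*)$, the isomorphism in (1) follows from Theorem \ref{thm:general}.

For (2), recall that $H^*(BK)$ embeds in the ring of polynomials on the Lie algebra of a maximal torus of $K$. A polynomial vanishing on all rational lines is zero. Hence a class on $BK$ is zero if it vanishes on $BS^1$ for every circle subgroup. This holds for the pullback of $u$, because $u$ vanishes on $V_n$.
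\end{proof}

\subsection{Proofs of the applications}

We use two known theorems. For a closed manifold $M$, the map $B\iota$ is a homology isomorphism for $\Homeo_0(M)$ by Thurston \cite{Thu74}, and for $\Diff^1_0(M)$ by Tsuboi \cite{Tsu}.

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Suppose that $B\iota^*u$ is bounded, and let $u_1$ be the restriction of $u$ to $B\Diff^1_0(M)$. Then $B\iota^*u_1$ is bounded. By Theorem \ref{thm:main} (2), it equals $B\iota^*u_2$ for a class $u_2$ vanishing on $BK$. Tsuboi's theorem gives $u_1=u_2$, so $u$ vanishes on $BK$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lowdim}]
For these manifolds there is a compact connected Lie group $K$, possibly trivial, with a smooth action such that $K\to\Diff^\infty_0(M)$ is a homotopy equivalence. For surfaces see \cite{Sma,EE}. For $3$-manifolds this combines geometrization with work of Hatcher, Ivanov, Gabai, McCullough--Soma, Bamler--Kleiner and others; see \cite{BK} and its references. The maps $\Diff^\infty_0(M)\to\Diff^r_0(M)\to\Homeo_0(M)$ are weak equivalences in these dimensions \cite{Ham,Cer,Hat}. So $H^*(BG)\to H^*(BK)$ is injective.

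The claim for $\Diff^r_0(M)$ now follows from Theorem \ref{thm:main} (2). The claim for $\Homeo_0(M)$ follows from Corollary \ref{cor:compact} and Thurston's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MMM}]
We may assume that $n\geq1$. Put $G=\Diff^\infty_+(\Sigma_h)$, so that $BG\simeq B\Mod_h$ \cite{EE}. Choose a $\Sigma_h$-bundle over a closed oriented $n$-manifold $X$ on which $\beta$ evaluates non-trivially. Apply Proposition \ref{prop:carrier} with $Y=Y'=\emptyset$, and let $\phi$ be a carried chain map.

Let $\overline\cE$ be the quotient of $\cE$ by isotopy; its vertex groups are isomorphic to $\Mod_h$. Each $U_s$ is a disjoint union of discs, so the image of $\cH_s$ in $\overline\cE$ has trivial vertex groups. Its unique morphism $v\to w$ is the class of $f^\theta_{wv}$. These images form a carrier, and their morphisms define the monodromy of the bundle. By Lemma \ref{lem:carrier}, the image of $\phi[X]$ in $C^{\ell^1}_n(\Mod_h)$ is homologous to the image of $[X]$ under the classifying map. Hence the pullback of $\beta$ is non-zero on the $\ell^1$-cycle $\phi[X]$.
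\end{proof}

\section{Defect and the sharp Milnor--Wood type inequality}\label{sec:MW}

We use the standard passage from $2$-chains to surfaces, as in \cite{Bav} and \cite[Chapter 2]{Cal}. The point is to estimate the contributions of the triangles and of the boundary edges separately.

\begin{lemma}\label{lem:surface}
Let $\mu\in Q(\Gamma)$ and $D=D(\mu)$. Every finite $2$-chain $z$ in the bar complex of $\Gamma$ satisfies
\[
|\mu(\partial z)|\leq\tfrac12D\,\|z\|_1+\tfrac32D\,\|\partial z\|_1.
\]
\end{lemma}

\begin{proof}
By scaling and continuity we may assume that $z$ is integral. Regard it as a collection of $\|z\|_1$ oriented triangles with edges labelled in $\Gamma$, and glue cancelling edges in pairs. This gives a compact oriented surface with $\|\partial z\|_1$ boundary edges, together with a map to $B\Gamma$.

Consider a component with $t$ triangles and $b$ boundary edges. It has $(3t+b)/2$ edges, so its Euler characteristic satisfies
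\begin{equation}\label{eq:chi}
-\chi\leq(t+b)/2.
\end{equation}
Closed components do not contribute to $\mu(\partial z)$. Suppose that the component has genus $g$ and boundary words $w_1,\dots,w_k$ with $k\geq1$. A product of conjugates of the $w_i$ is then a product of $g$ commutators. If $g\geq1$, then \eqref{eq:Bavard} gives
\[
\Big|\sum_i\mu(w_i)\Big|\leq(k-1)D+(2g-1)D=-\chi D.
\]
If $g=0$ and $k\geq2$, then $w_k^{-1}$ is a product of conjugates of the other words, and the bound is $(k-2)D=-\chi D$. For a disc the sum is zero. In every case the sum has absolute value at most $(t+b)D/2$. Splitting the words into their letters changes it by at most $bD$. Summing over the components proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
(1) Give $C_2(\Gamma)\oplus C_1(\Gamma)$ the seminorm $(z,y)\mapsto\frac12D\|z\|_1+\frac32D\|y\|_1$. By Lemma \ref{lem:surface}, it dominates the linear form $(z,\partial z)\mapsto\mu(\partial z)$ on the graph of $\partial$. A Hahn--Banach extension consists of a $2$-cochain $a$ and a $1$-cochain $f$ with
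\[
\delta\mu=a+\delta f,\qquad\|a\|_\infty\leq D/2,\qquad\|f\|_\infty\leq3D/2.
\]
Hence $\|\bd\mu\|_\infty\leq D/2$. The opposite inequality is \eqref{eq:Bavard}.

(2) The map $\pi^*\colon H^2_b(G)\to H^2_b(\tG)$ is an isometric isomorphism. So (1) gives $2\|c\|_\infty\leq D(\mu)$ whenever $\fd(\mu)=c$. The cocycles representing $c$ are characterized by their values on finite cycles, and thus form a closed set for pointwise convergence. By Tychonoff's theorem, one of them, say $b$, has norm $\|c\|_\infty$. Since $c\in\im(\fd)$, we have $\pi^*c=0$. Therefore $\pi^*[b]=\bd\mu$ for some $\mu\in Q(\tG)$. This $\mu$ satisfies $\fd(\mu)=c$ and, by (1), $D(\mu)\leq2\|c\|_\infty$. Hence the minimum exists and $D_c=2\|c\|_\infty$.

The simplicial volume of $\Sigma_h$ is $4h-4$ \cite{Gro}, so
\[
|\langle c(E),[\Sigma_h]\rangle|\leq\|c\|_\infty(4h-4)=D_c(2h-2).
\]
Conversely, suppose that the inequality holds with a constant $A\geq0$ in place of $D_c$. An integral $2$-cycle $z$ of $G^\delta$ glues to a closed surface with $\|z\|_1$ triangles, carrying a foliated $G$-bundle. Its spherical components contribute nothing to $\langle c,z\rangle$. By \eqref{eq:chi} we obtain $|\langle c,z\rangle|\leq\frac A2\|z\|_1$. The same bound follows for real cycles by scaling and approximation. The Hahn--Banach theorem now gives a cocycle of norm at most $A/2$ representing $c$. Hence $D_c\leq A$.
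\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H2}]
By Theorem \ref{thm:main} (1), we have $\im(c_G)=\im(\fd)\subset\Ker(\pi^*)$ in degree two. Since $\pi^*$ is an isomorphism on bounded cohomology, the comparison map $H^2_b(\tG)\to H^2(\tG)$ is zero. By \eqref{eq:les}, the map $(\pi^*)^{-1}\circ\bd$ induces an isomorphism $Q(\tG)/H^1(\tG)\to H^2_b(G)$. It is isometric for the norm $D/2$ by Theorem \ref{thm:norm} (1).
\end{proof}

\end{document}
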